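\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\i{^{-1}}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\FF{\mathbb F}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Kac-Moody groups over finite fields]{On normal subgroups and characters of Kac-Moody groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a minimal Kac-Moody group over a finite field, generated by its root groups, whose Weyl group is irreducible and neither finite nor affine. We prove that the derived group of $G$ is simple modulo its center. Caprace and R\'emy proved this for fields large enough to make $G$ a lattice of its twin building, and left the small fields open.

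For split $G$ we also prove that every extremal trace on $G$ is one-dimensional or supported on the center. The proofs use no ergodic theory. They combine good elements of the Weyl group with a cyclic shift on double Bruhat cells.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Let $(W,S)$ be a Coxeter system of finite rank. We assume throughout that it is of {\it indefinite type}, by which we mean irreducible and neither finite nor affine. By a {\it Kac-Moody group} over $\FF_q$ we mean the subgroup generated by the root groups in a minimal Kac-Moody group, either split \cite{T1} or almost split \cite{R2}. Such a group $G$ is finitely generated, and its center $Z$ is finite.

Suppose that $G$ has Weyl group $W$. Caprace and R\'emy \cite{CR} proved that $[G,G]$ is simple modulo its center provided that
\[\tag{*} \sum_{w \in W} q^{-l(w)}<\infty,\]
which is the case for $q \ge |S|$. Their proof has two parts. The description of the finite quotients of $G$ is valid for every $q$. The finiteness of all proper quotients of $G/Z$ comes from the normal subgroup theorem of Bader, Shalom and R\'emy \cite{BS, Sh, R3}. That theorem needs $G$ to be a lattice in the product of its two completions, and this is what (*) expresses \cite{R1}.

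Simplicity over the remaining fields is recorded as an open question in the introduction of \cite{CR}. The question arises for every $q$. For instance, if the Cartan matrix has size $n$ and all its off-diagonal entries are $-2$, then (*) fails as soon as $n>q$. For the locally compact completions of $G$, abstract simplicity is a different problem, solved in \cite{CER} and \cite{Ma}.

\subsection{} Our first result answers the question.

\begin{thmA}
Let $G$ be a split or almost split Kac-Moody group over any finite field, with Weyl group of indefinite type. Then $[G,G]$ has finite index in $G$, and $[G,G]/(Z \cap [G,G])$ is simple.
\end{thmA}

For split $G$ and $q \ge 4$ we have $G=[G,G]$, so $G/Z$ itself is simple. The new ingredient is a normal subgroup theorem that does not ask for a lattice.

\begin{thmB}
Let $G$ be generated by the root groups of a twin root datum of indefinite type, and let $Z$ be its center. Assume that the root groups are finite. Then every nontrivial normal subgroup of a finite index subgroup of $G/Z$ has finite index.
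\end{thmB}

\subsection{} A {\it trace} on a group is a positive definite class function $\varphi$ with $\varphi(1)=1$. The extreme points of the convex set of traces are called {\it characters}. The indicator function of a normal subgroup is a trace, so the next result strengthens the normal subgroup theorem.

\begin{thmC}
Let $G$ be a split Kac-Moody group over any finite field, with Weyl group of indefinite type. Then every character of $G$ either is a homomorphism $G \to \CC^\times$ or vanishes outside $Z$.
\end{thmC}

In particular, an ergodic probability measure preserving action of $G/Z$ is either essentially free or carried by one finite orbit. See Corollary \ref{free}.

Rigidity of this kind was found by Bekka \cite{Be} for $SL_n(\ZZ)$ with $n \ge 3$, and by Peterson and Thom \cite{PT} for $SL_2$ over certain rings with infinitely many units. The general methods for products of groups \cite{CP, BBHP} concern lattices, and they give full rigidity with the help of further input such as property (T) or the Howe-Moore property. For groups acting on non-affine buildings, these properties are studied in recent work of Caprace and Thom \cite{CT}. Theorem C uses neither of them, and it holds whether or not $G$ is a lattice.

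\subsection{} The method comes from He's work \cite{He} on conjugacy in loop groups. There an element $w$ is called {\it good} if $l(w^n)=n\,l(w)$ for all $n \ge 1$. Such elements are now also called straight. Cyclic shifts $xy \mapsto yx$, in the manner of Deligne and Lusztig \cite{DL}, reduce questions on arbitrary double cosets to the double cosets of good elements. These are easy to handle because their powers are again single double cosets.

We apply this idea to the two Bruhat decompositions of $G$ simultaneously. Every noncentral element has a conjugate $g$ in a cell
$$B_+ \dot v B_+ \cap B_- \dot v' B_-$$
for which all alternating products of $v^{\pm 1}$ and $(v')^{\pm 1}$ are reduced. The cyclic shift of the good element $v (v')\i$ lifts to an injective map between such cells. The cells are finite, so some iterate of this map fixes $g$. Writing this out, we find that a commutator $[g,h]$ is the product of an element of a finite unipotent group and a representative of a good element of $W$. See Theorem \ref{key}. All three theorems follow from this fact.

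Several other ideas are borrowed. Up to an involution, the lifted shift is the twist of Fomin and Zelevinsky \cite{FZ}, which Williams \cite{Wi} extended to Kac-Moody groups. Its periodicity replaces the unit congruent to $1$ modulo a matrix entry in Serre's treatment of $SL_2$ \cite{Se}. The passage from a relation in $W$ to a collapse of the root groups is modelled on \cite{CR}. The use of orthogonal conjugates to show that a trace vanishes is taken from \cite{Be} and \cite{PT}.

\subsection{} Section 1 contains the facts on walls and good elements that we need. In section 2 we carry out the reduction and prove Theorem \ref{key}. Theorems A and B are proved in section 3, and Theorem C in section 4.

\section{Walls and good elements}

\subsection{}\label{walls} For $s \in S$, put $\a_s=\{x \in W; l(sx)>l(x)\}$. A {\it root} is a subset of $W$ of the form $\a=w\a_s$. Its complement is a root, denoted by $-\a$, and the reflection $r_\a=wsw\i$ exchanges $\a$ and $-\a$. The pair $\{\pm \a\}$ is the {\it wall} of $\a$. The walls of the $\a_s$ are the {\it simple walls}. A wall {\it cuts} a subset $X \subset W$ if both of its sides meet $X$. Two walls {\it cross} if each cuts both sides of the other.

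The distance $d(x,y)=l(x\i y)$ is the number of walls separating $x$ from $y$. Hence a strictly decreasing sequence of roots has empty intersection. We also recall that

(a) if $x,y \in \a$, then $d(x,r_\a y)>d(x,y)$.

A product $x_1 \cdots x_n$ is {\it reduced} if its length is $\sum l(x_j)$. If $xy$ is reduced, we call $x$ a {\it prefix} of $xy$. This happens exactly when no wall separates $x$ from both $1$ and $xy$.

\subsection{}\label{facts} Let $V=\RR^S$ be the geometric representation, with its invariant form $(\, ,\,)$. Each root $\a$ corresponds, equivariantly, to a vector $e_\a$ with $(e_\a,e_\a)=1$. We use two known results. The first is due to Brink and Howlett \cite{BH}; see also \cite[4.5 and 4.7]{BB}. The second is \cite[Theorem 14]{CR}, and it needs $W$ to be of indefinite type.

(a) One of $\a,\b$ contains the other if and only if $(e_\a,e_\b) \ge 1$. Thus their walls cross if and only if $|(e_\a,e_\b)|<1$. In that case $r_\a r_\b$ has finite order, and $(e_\a,e_\b)$ lies in a finite set depending only on $(W,S)$.

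(b) If $\a \cap \b=\emptyset$ and $\b \neq -\a$, then some root is disjoint from both $\a$ and $\b$.

\subsection{}\label{deep} For roots $\a,\b$, we write $\b \Subset \a$ if

(i) no wall cuts both $\b$ and $-\a$, and

(ii) there is a root $\d$ with $\b \subset \d \subset \a$ and $\b \subset r_\d \a$.

This relation is $W$-invariant. It implies $\b \subsetneq \a$, it is equivalent to $-\a \Subset -\b$, and it persists when $\b$ is replaced by a smaller root or $\a$ by a larger one. The purpose of (ii) will appear in Lemma \ref{comm}. We write $\b \ll \a$ if $\b \Subset \d_2 \Subset \d_1 \Subset \a$ for some roots $\d_1,\d_2$.

\begin{lem}\label{exist}
There exist roots with $\b \Subset \a$.
\end{lem}

\begin{rmk}
Condition (i) is the strong separation familiar from the study of rank one isometries; compare \cite{CF} and \cite{CS}. We include a direct proof.
\end{rmk}

Proof. Suppose first that $|(e_\a,e_\b)| \le 1$ for all roots. Then the $e_\a$ have bounded image in $V/V^\perp$, so $W$ preserves a scalar product $\langle\, ,\,\rangle$ on this space. Since $s$ acts as an orthogonal reflection, $(x,e_{\a_s})=\langle x,e_{\a_s}\rangle/\langle e_{\a_s},e_{\a_s}\rangle$. Both forms are symmetric and the Coxeter graph is connected, so the denominator is independent of $s$. Then $(\, ,\,)$ is positive semidefinite and $W$ is finite or affine, contrary to our assumption.

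Call a pair of roots $\a,\b$ {\it hyperbolic} if $\a \cap \b=\emptyset$ and $|(e_\a,e_\b)|>1$. By the above and \ref{facts}(a), such pairs exist. Let $E(\a,\b)$ be the span of the $e_\g$ such that the wall of $\g$ cuts both $\a$ and $\b$. Choose a hyperbolic pair for which $E=E(\a,\b)$ has minimal dimension.

Let $\Pi$ be the plane spanned by $e_\a$ and $e_\b$. It has signature $(1,1)$, and $V=\Pi \oplus \Pi^\perp$. The element $t=r_\a r_\b$ fixes $\Pi^\perp$ pointwise. On $\Pi$ it has determinant $1$ and trace $4(e_\a,e_\b)^2-2>2$. So it has isotropic eigenvectors $f_\pm \in \Pi$ with eigenvalues $\lambda^{\pm 1}$, where $\lambda>1$. Neither of them is orthogonal to $e_\a$ or to $e_\b$. From $t(-\b)=r_\a \b \subset \a \subsetneq -\b$ we get $t\a \subsetneq \a$ and $t\i \b \subsetneq \b$.

We show that

(a) $E$ is orthogonal to $\Pi$.

For $n \ge 1$, the pair $t^n\a, t^{-n}\b$ is hyperbolic, and $E(t^n\a,t^{-n}\b)=E$ by minimality. Suppose that the wall of $\g$ cuts both of these roots. For $|k| \le n$ we have $t^n\a \subset t^k\a \subset -t^{-n}\b$, so it crosses the wall of $t^k\a$. Hence $c_k=(e_\g,t^k e_\a)$ satisfies $|c_k|<1$ for $|k| \le n$. The sequence $(c_k)_{k \in \ZZ}$ is a linear combination of $\lambda^k$ and $\lambda^{-k}$. It is determined by $(c_0,c_1)$, and it is unbounded unless it is zero. By \ref{facts}(a), there are finitely many possibilities for $(c_0,c_1)$. So for $n$ large, independently of $\g$, we have $c_0=c_1=0$. As $e_\a$ and $te_\a$ span $\Pi$, (a) follows.

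Now suppose that $E$ contains some $e_\g$. The span of the $e_\d$ with $(e_\d,f_-) \neq 0$ is $W$-stable, because a reflection either fixes $f_-$ or is the reflection in one of these vectors. It contains $e_\a$, so it equals $V$ by irreducibility of $(W,S)$. Thus there is $\d$ with $(e_\d,f_-) \neq 0$ and $(e_\d,e_\g) \neq 0$. The $f_+$-component of $e_\d$ is nonzero, so $|(t^n e_\d,e_\a)|$ and $|(t^n e_\d,e_\b)|$ tend to infinity with $n$.

The roots $t^{-n}\a$ exhaust $W$. So for $n$ large the wall of $t^n\d$ cuts $\a$, and it does not cross the wall of $\a$. One of $\pm t^n\d$, say $\a'$, is then contained in $\a$. The pair $\a',\b$ is hyperbolic, and $E(\a',\b)=E$ by minimality. By (a) for this pair, $(e_{\a'},e_\g)=0$. But $t$ fixes $e_\g$, so $(e_{\a'},e_\g)=\pm(e_\d,e_\g) \neq 0$. This contradiction shows that $E=0$, that is, no wall cuts both $\a$ and $\b$.

Finally, $-\b$ and $r_\b\a$ are disjoint and not opposite. By \ref{facts}(b) there is a root $\g \subset \b \cap r_\b(-\a)$. Then $\g \Subset -\a$, with $\b$ as the intermediate root. \qed

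\subsection{}\label{chain} A {\it chain} is a sequence of roots $(\g_n)_{n \ge 0}$ with $\g_{n+1} \Subset \g_n$. Chains exist: if $\b \Subset \a$ and $t=r_\b r_\a$, then $t\a \subset \b$, so $(t^n\a)$ is a chain.

A given finite set is disjoint from $\g_n$ for $n$ large. So a given wall cuts $-\g_n$ for $n$ large, and therefore

(a) a given wall cuts only finitely many terms of a chain.

\begin{lem}\label{basic}
Let $\a,\b$ be roots and $w \in W$.

(1) If $\a \cap \b \neq \emptyset$, then $\a \cap \b$ contains all terms of some chain.

(2) There are disjoint roots $\a' \subset \a$ and $\b' \subset \b$. There is $u \in \a$ with $u\i \in \b$.

(3) If $w \neq 1$, there is a root $\g \subset \a$ with $w\g \cap \g=\emptyset$.

(4) The set $\{y \in W; wy \text{ is reduced}\}$ contains a root.

(5) If $W_0 \neq \{1\}$ is a normal subgroup of $W$, then $h\a \subset \b$ for some $h \in W_0$.
\end{lem}

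Proof. (1) Let $(\g_n)$ be a chain. For $n$ large, $\g_n$ or $r_\a\g_n$ lies in $\a$. So every root contains a chain, and it suffices to find a root in $\a \cap \b$. This is clear if one of $\a,\b$ contains the other, and it is \ref{facts}(b) if $-\a$ and $-\b$ are disjoint.

In the remaining case the walls cross, and $D=\langle r_\a,r_\b\rangle$ is finite. Take $n$ such that neither wall cuts any $h\g_n$ with $h \in D$. Fix $x \in \a \cap \b$ and $y \in \g_n$, and choose $h \in D$ minimizing $d(x,hy)$. By \ref{walls}(a), $hy \in \a \cap \b$. Hence $h\g_n \subset \a \cap \b$.

(2) By (1), $\b$ contains a root $\d \neq \b$, and $\b \setminus \d$ contains a root $\d'$. A late term $\a'$ of a chain in $\a$ is cut by neither of their walls, so it is disjoint from $\d$ or from $\d'$. This gives $\a'$ and $\b'$. After shrinking them, neither contains $1$. Put $u=r_{\a'}r_{\b'}$. Since $r_{\b'} \in \b' \subset -\a'$, we have $u \in \a'$. Similarly $u\i \in \b'$.

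(3) Take a root $\mu \subset \a$ cut by no simple wall. For each $s$, one of $\pm\a_s$ lies in $-\mu$, so one of $\pm r_\mu\a_s$ lies in $\mu$. The corresponding vectors form a basis of $V$, and $W$ acts faithfully on $V$. So $w\d \neq \d$ for some root $\d \subset \a$. One of $\d \setminus w\d$ and $\d \setminus w\i\d$ is nonempty, and any root $\g$ inside it will do.

(4) We show by induction on $l(w)$ that the set of elements with prefix $w$ contains a root. This is trivial for $w=1$. Let $\g$ be such a root for $w$, and let $l(sw)>l(w)$. We may assume that the wall of $\a_s$ does not cut $\g$. Let $*$ be the Demazure product. If $x=wy \in \g$, then $s*x=(sw)*y$ has prefix $sw$. The set $s*\g$ is $\g$ or $s\g$, hence a root.

(5) Choose disjoint roots $\g \subset -\a$ and $\d \subset \b$. Suppose that $h_\g,h_\d \in W_0$ satisfy $h_\g(-\g) \subset \g$ and $h_\d(-\d) \subset \d$. Then $h_\d h_\g \a \subset h_\d\g \subset \d \subset \b$. If $W_0=W$, we can take the two reflections.

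In general, let $1 \neq h \in W_0$. By (3) there is a root $\mu$ with $h\mu \cap \mu=\emptyset$. By the case just treated, $x(-\g) \subset \mu$ for some $x \in W$. Then $h_\g=x\i hx$ has the required property, and $h_\d$ is found in the same way. \qed

\subsection{} We call $a \in W$ a {\it barrier} if there are roots $\g_4 \Subset \g_3 \Subset \g_2 \Subset \g_1 \Subset \g_0$ with $a \in \g_4$ and $1 \notin \g_0$. The inverse of a barrier is a barrier, as one sees from the roots $-a\i\g_j$. An element having a barrier as a prefix is a barrier. Every root contains a barrier.

\begin{lem}\label{barrier}
Let $a$ be a barrier.

(1) If $xa$ and $ay$ are reduced, then $xay$ is reduced.

(2) If $a$ is good, there is a root $\g$ with $1 \notin \g$, $a \in \g$ and $a\g \ll \g$.
\end{lem}

Proof. Let the $\g_j$ be as in the definition.

(1) We have $x\i,1 \in -\g_0$ and $a,ay \in \g_4$. Join $x\i,1,a,ay$ in this order by minimal galleries. By hypothesis, a wall crossed twice is crossed by the first and by the third gallery. It would then cut both $-\g_0$ and $\g_4$, which is impossible.

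(2) The wall of $a\g_0$ separates $a$ from $a^2$, and both lie in $\g_4$. So it does not cut $-\g_3$. It does not separate $1$ from $a$, so $1 \notin a\g_0$. Since $1 \in -\g_3$, we get $a\g_0 \subset \g_3$. Take $\g=\g_0$. \qed

\subsection{}\label{ab} By Lemma \ref{basic}(4), there is a barrier $a$ having a Coxeter element as a prefix. In particular $a$ has full support, that is, every $s \in S$ occurs in its reduced expressions. By the same lemma, there is a barrier $b$ such that $a\i b$ is reduced. We fix $a$ and $b$.

A pair $(v,v')$ in $W$ is called {\it admissible} if $a$ is a prefix of $v$ and of $v\i$, and $b$ is a prefix of $v'$ and of $(v')\i$.

\begin{prop}\label{good}
Let $(v,v')$ be admissible. Then any product whose factors lie alternately in $\{v^{\pm 1}\}$ and in $\{(v')^{\pm 1}\}$ is reduced. If it starts with $v^{\pm 1}$ and ends with $(v')^{\pm 1}$, then it is a good barrier with full support.
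\end{prop}

Proof. Each of $v^{\pm 1}$ is a reduced product $xa\i$, and each of $(v')^{\pm 1}$ is a reduced product $by$. Applying Lemma \ref{barrier}(1) to $b$ and then to $a\i$, we see that $xa\i by$ is reduced. Taking inverses, we obtain the products of two factors in the other order. All factors are barriers, so longer products are reduced by induction and Lemma \ref{barrier}(1).

In the last assertion, the product has prefix $a$, and its powers are again alternating. \qed

\section{Reduction to good elements}

\subsection{}\label{trd} Let $(G,(U_\a))$ be a twin root datum of type $(W,S)$ in the sense of \cite{T2}, also called an RGD system. We assume that the $U_\a$ are finite and generate $G$. Kac-Moody groups over finite fields are examples.

Let $T$ be the intersection of the normalizers of the $U_\a$. Let $U_+$ (resp. $U_-$) be generated by the $U_\a$ with $1 \in \a$ (resp. $1 \notin \a$), and put $B_\pm=TU_\pm$. Let $N$ be the monomial subgroup, so that $N/T=W$. We fix a representative $\dot w \in N$ of each $w \in W$. The following facts can be found in \cite[Chapter 8]{AB}.

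(a) We have $\dot w U_\a \dot w\i=U_{w\a}$, and $r_\a$ has a representative in $\langle U_\a,U_{-\a}\rangle$. In particular, $G$ is generated by the $U_{\pm\a_s}$.

(b) $(B_+,N)$ and $(B_-,N)$ are $BN$-pairs, and $U_{\mp\a_s} \setminus \{1\} \subset B_\pm \dot s B_\pm$. Moreover $G=\sqcup_{w} B_- \dot w B_+$ and $B_+ \cap B_-=T$.

(c) The group $U_w=U_+ \cap \dot w U_- \dot w\i$ is finite. It is the product of the $U_\a$ with $1 \in \a$ and $w \notin \a$, in the order given by any minimal gallery from $1$ to $w$. The set $U_w \dot w$ is a system of representatives both for $B_+ \dot w B_+/B_+$ and for $B_- \backslash B_- \dot w B_-$.

(d) The intersection of the conjugates of $B_+$ is the center $Z$ of $G$, and $Z \subset T$. The group $G/Z$ inherits a twin root datum with the same root groups, and its center is trivial.

The group $T$ acts on the finite groups $U_{\pm\a_s}$ with common kernel $Z$, so $T/Z$ is finite. For a Kac-Moody group over a finite field, $T$ itself is finite. Since Theorem B concerns only $G/Z$, {\it we assume from now on that $T$ is finite}.

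By (a) and (c), we have

(e) for $x,y \in W$, the $U_\a$ with $x \in \a$ and $y \notin \a$ generate a finite group.

\subsection{}\label{cells} Put $C(w)=U_w \dot w T$. Then $C(w) \subset B_+ \dot w \cap \dot w B_-$, and \ref{trd}(c) gives

(a) $C(w)C(w')=C(ww')$ whenever $ww'$ is reduced.

Put $G^{v,v'}=B_+ \dot v B_+ \cap B_- \dot v' B_-$. On this set, the map $g \mapsto (gB_+,gB_-)$ takes finitely many values, and its fibers are cosets of $T$. Hence

(b) $G^{v,v'}$ is finite.

In the next two statements $B$ is either $B_+$ or $B_-$, and we write $BwB$ for $B \dot w B$.

\begin{lem}\label{cancel}
Let $\g_2 \Subset \g_1 \Subset \g_0$ with $1 \notin \g_0$. Let $x=uf$ be a reduced product with $u \in \g_2$, and let $y \notin \g_0$. If $BtB \subset Bx\i ByB$, then $f\i$ is a prefix of $t$.
\end{lem}

Proof. Note that $x \in \g_2$. For $y' \in W$, let
$$\kappa(y')=\tfrac12 \bigl(d(1,x)+d(1,y')-d(x,y')\bigr)$$
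be the number of walls separating $1$ from both $x$ and $y'$. Let $k$ be the number of walls separating $1$ from the whole of $\g_1$. Then $\kappa \ge k$ on $\g_1$.

A wall counted by $\kappa(y)$ cuts $-\g_0$. So it does not cut $\g_1$, and it is one of these $k$ walls. The wall of $\g_1$ is one of the $k$ walls and is not counted by $\kappa(y)$. Hence $\kappa(y)<k$.

Write $u=s_1 \cdots s_n$ in reduced form and put $u_j=s_1 \cdots s_j$. Any double coset in $Bu\i ByB$ is $Bt_nB$ for a sequence $t_0=y,t_1,\ldots,t_n$ of the following kind: at each step, either $t_j=s_jt_{j-1}$, or $t_j=t_{j-1}$ and $l(s_jt_{j-1})<l(t_{j-1})$.

Put $y_j=u_jt_j$. In the first case $y_j=y_{j-1}$. In the second case, $y_j$ is the mirror image of $y_{j-1}$ in the wall between $u_{j-1}$ and $u_j$, with $y_{j-1}$ on the side of $x$ and $y_j$ on the side of $1$. Then $\kappa(y_j)<\kappa(y_{j-1})$ by \ref{walls}(a). It follows that $\kappa(y_n)<k$, so $y_n=ut_n \notin \g_1$.

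A wall separating $u$ from $x$ cuts $\g_2$. So it does not cut $-\g_1$, and it does not separate $1$ from $ut_n$. It does not separate $1$ from $u$ either. Thus no wall separates $u$ from both $x$ and $ut_n$, which means that $f\i t_n$ is reduced. Since $Bx\i B=Bf\i Bu\i B$, the element $t$ is one of these products $f\i t_n$. \qed

\begin{lem}\label{push}
Let $w,c \in W$ with $w \neq 1$. There is $y \in W$ such that, whenever $BtB \subset By\i BwByB$, the element $c$ is a prefix of both $t$ and $t\i$.
\end{lem}

Proof. By Lemma \ref{basic}(4), (3) and (1), there are roots $\g_2 \Subset \g_1 \Subset \g_0$ such that $wx$ is reduced for all $x \in \g_0$, $w\g_0 \cap \g_0=\emptyset$ and $1 \notin \g_0$. The first condition gives $1 \notin w\g_0$. By Lemma \ref{basic}(4) and (2), there is $u \in \g_2$ such that $cu\i$ is reduced.

Put $y=uc\i$. Then $y \in \g_2$, the product $wuc\i$ is reduced, and $BwByB=BwyB$. As $wy \notin \g_0$, Lemma \ref{cancel} shows that $c$ is a prefix of $t$.

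We also have $Bt\i B \subset B(wy)\i ByB$, with $wy=(wu)c\i$, $wu \in w\g_2$ and $y \notin w\g_0$. Lemma \ref{cancel} for the roots $w\g_j$ shows that $c$ is a prefix of $t\i$. \qed

\begin{prop}\label{reduce}
Every element of $G \setminus Z$ is conjugate to an element of $G^{v,v'}$ for some admissible pair $(v,v')$.
\end{prop}

Proof. Let $g \notin Z$. By \ref{trd}(d), we may assume that $g \in B_+ \dot w B_+$ with $w \neq 1$. After conjugation by an element of $B_+$, we have $g \in \dot w B_+$. Then $g \notin B_-$ by \ref{trd}(b). So $g \in G^{w,w'}$ with $w' \neq 1$.

Let $y$ be given by Lemma \ref{push} for $B_+$, $w$ and $c=a$. Write $y=s_1 \cdots s_n$ in reduced form, and let $h$ be a product of nontrivial elements of $U_{-\a_{s_1}},\ldots,U_{-\a_{s_n}}$. Then $h \in U_- \cap B_+ \dot y B_+$. Hence $h\i gh \in G^{v,w'}$, where $a$ is a prefix of $v$ and of $v\i$.

Now exchange the two signs and repeat the argument with $w'$ and $c=b$. This time we conjugate by an element of $U_+$, so $v$ does not change. \qed

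\subsection{} We now define the cyclic shift. Let $v,v' \in W$ and $g \in G^{v,v'}$. By \ref{trd}(c), there are unique elements $p \in U_v \dot v$ and $p' \in U_{v'} \dot v'$ with $g \in pB_+$ and $g \in B_-p'$. Set
$$\theta(g)=p\i g\, (p')\i.$$

\begin{lem}\label{shift}
The map $\theta$ sends $G^{v,v'}$ injectively into $G^{(v')\i,v\i}$.
\end{lem}

Proof. We have $\theta(g) \in B_+(p')\i$ and $\theta(g) \in p\i B_-$. Since $p' \in B_+ \dot v'$ and $p \in \dot v B_-$, the element $\theta(g)$ lies in the stated cell. Moreover, $\theta(g)$ determines the cosets $p'B_+$ and $B_-p$. By \ref{trd}(c) it determines $p'$ and $p$, and hence $g$. \qed

\

We write $[g,h]=g\i h\i gh$.

\begin{thm}\label{key}
Every element of $G \setminus Z$ has a conjugate $g$ with the following property. There is $h \in G$ such that, for each $m \ge 1$, we have $[g,h^m] \in C(z_m)$ for some good barrier $z_m$ with full support.
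\end{thm}

Proof. By Proposition \ref{reduce}, we may take $g \in G^{v,v'}$ with $(v,v')$ admissible. By Lemma \ref{shift} and \ref{cells}(b), $\theta^2$ is a permutation of the finite set $G^{v,v'}$. So $\theta^{2k}(g)=g$ for some $k \ge 1$.

Let $p_j,p'_j$ be the elements used in the $j$-th application of $\theta$. For odd $j$, $p_j \in C(v)$ and $p'_j \in C(v')$. For even $j$, $p_j \in C((v')\i)$ and $p'_j \in C(v\i)$. Put $h=p_1p_2 \cdots p_{2k}$ and $h'=p'_{2k} \cdots p'_2p'_1$. Then $h\i g\,(h')\i=g$, that is, $g\i h\i g=h'$. Hence
$$[g,h^m]=(h')^m h^m \in \bigl(C(v\i)\,C(v')\bigr)^{km} \bigl(C(v)\,C((v')\i)\bigr)^{km}.$$
By Proposition \ref{good}, the product $z_m=(v\i v')^{km}(v(v')\i)^{km}$ is reduced, and it is a good barrier with full support. By \ref{cells}(a), the set on the right is $C(z_m)$. \qed

\section{Normal subgroups}

\subsection{} Suppose that $G$ is a split Kac-Moody group. Each root $\a \subset W$ corresponds to a real root $\hat\a$ of the Kac-Moody algebra, with coroot $\hat\a^\vee$, in such a way that $\a=\{x \in W; x\i\hat\a>0\}$. If $\b \subsetneq \a$, then the pair is prenilpotent. By the defining relations \cite{T1}, $[U_\a,U_\b]$ then lies in the group generated by the $U_\g$ with $\hat\g=j\hat\a+k\hat\b$ for integers $j,k \ge 1$.

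\begin{lem}\label{comm}
Let $G$ be a split Kac-Moody group. If $\b \ll \a$, then $U_\a$ and $U_\b$ commute.
\end{lem}

Proof. We first show that

(a) if $\g \subset \a$, then $\langle\hat\a,\hat\g^\vee\rangle \ge 1$.

Otherwise $r_\g\hat\a=\hat\a+c\hat\g$ with $c \ge 0$, so $r_\g\a \supset \a \cap \g=\g$. But $r_\g\a$ also contains $r_\g\g=-\g$, which is absurd. Next,

(b) if $\g \Subset \a$, then $\langle\hat\a,\hat\g^\vee\rangle \ge 2$.

Indeed, take $\d$ with $\g \subset \d \subset \a$ and $\g \subset r_\d\a$. Then
$$\langle\hat\a,\hat\g^\vee\rangle=\langle r_\d\hat\a,\hat\g^\vee\rangle+\langle\hat\a,\hat\d^\vee\rangle\langle\hat\d,\hat\g^\vee\rangle,$$
and (a) applies to the three pairings on the right.

Now let $\b \Subset \d_2 \Subset \d_1 \Subset \a$, and suppose that $\hat\g=j\hat\a+k\hat\b$ is a real root with $j,k \ge 1$. Then $\b \subset \g \subset \a$. The wall of $\g$ does not cut both $\d_2$ and $-\d_1$, so $\d_2 \subset \g$ or $\g \subset \d_1$. Thus $-\g \Subset -\b$ or $\g \Subset \a$. By (a) and (b),
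$$2=\langle\hat\g,\hat\g^\vee\rangle=j\langle\hat\a,\hat\g^\vee\rangle+k\langle\hat\b,\hat\g^\vee\rangle \ge 3.$$
So there is no such root. \qed

\begin{prop}\label{normal}
Let $G$ be as in \ref{trd}, and let $K$ be a normal subgroup not contained in $Z$. Then $G/K$ is finite. If $G$ is a split Kac-Moody group, then $G/K$ is abelian.
\end{prop}

Proof. By Theorem \ref{key}, $K$ contains an element $un$, where $z \neq 1$ is good, $u \in U_z$ and $n \in \dot zT$. As $u$ has finite order, some positive power of $n$ lies in $K$. As $z$ has infinite order, the image $W_0$ of $K \cap N$ in $W$ is a nontrivial normal subgroup. For $h \in W_0$ and any root $\a$, the groups $U_\a$ and $U_{h\a}$ have the same image in $G/K$.

By Lemma \ref{basic}(5), we can move the $2|S|$ roots $\pm\a_s$, each by its own element of $W_0$, to a decreasing sequence of roots. The corresponding root groups generate a finite group by \ref{trd}(e), and this group maps onto $G/K$.

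Let $G$ be split and let $\a,\b$ be any roots. By Lemma \ref{basic}(1) and (5), $h\b \ll \a$ for some $h \in W_0$. By Lemma \ref{comm}, the images of $U_\a$ and $U_\b$ commute. \qed

\subsection{} Proof of Theorem B. By \ref{trd}(d) we may assume that $Z=\{1\}$. Let $K \neq \{1\}$ be a subgroup normalized by a subgroup $G_1$ of finite index. We may take $G_1$ normal in $G$. By Proposition \ref{normal}, it suffices to find a nontrivial normal subgroup of $G$ inside $K$.

By Theorem \ref{key}, applied with $m$ such that $h^m \in G_1$, we have $K \cap G_1 \neq \{1\}$. So we may assume that $K \subset G_1$. The group $K$ has finitely many conjugates, and we replace it by a minimal nontrivial intersection of some of them. Distinct conjugates of $K$ are now normal subgroups of $G_1$ with trivial intersection, so they commute. We show that $K$ is normal in $G$.

By Theorem \ref{key}, after conjugating $K$ we may assume that it contains an element $un$ with $u \in U_z$ and $n \in \dot zT$, where $z$ is good and has full support. Choose $j \ge 1$ with $n^j \in G_1$. Since $z$ is good, $(un)^j=u'n^j$ with $u' \in U_{z^j}$. Then $u'$ is an element of finite order of $G_1$, so $n^j$ has finite order in $G_1/K$. Thus $n^k \in K$ for some $k \ge 1$.

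Let $\a$ be a root whose wall separates $1$ from $z$, and let $x \in U_\a$. Since $z$ is good, both $\a$ and $z^k\a$ contain the same one of the two elements $1,z^{k+1}$, and neither contains the other. By \ref{trd}(e), the element
$$(xn^kx\i)\,n^{-k} \in U_\a U_{z^k\a}$$
has finite order. If $xKx\i \neq K$, this element lies in the direct product $xKx\i \times K$, and its component $n^{-k}$ has infinite order. Hence $x$ normalizes $K$.

Write $z=s_1 \cdots s_r$ in reduced form. We have shown that the normalizer of $K$ contains $U_{\pm s_1 \cdots s_{j-1}\a_{s_j}}$ for all $j$. By \ref{trd}(a) and induction on $j$, it contains $U_{\pm\a_{s_j}}$ for all $j$. Since $z$ has full support, the normalizer is $G$. \qed

\subsection{} Proof of Theorem A. The group $G'=[G,G]$ has finite index, because $G$ is generated by finitely many finite groups. Moreover,

(a) every subgroup of finite index in $G$ contains $G'$.

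For split $G$, this follows from Proposition \ref{normal}. For almost split $G$, it is the part of the Simplicity theorem in the introduction of \cite{CR} that holds for all $q$.

Let $K$ be a normal subgroup of $G'$ not contained in $Z$. By Theorem B, $KZ$ has finite index in $G$. As $Z$ is finite, so does $K$. By (a), $K=G'$. \qed

\section{Characters}

\subsection{} In this section $G$ is a split Kac-Moody group over a finite field of characteristic $p$. Let $\varphi$ be a character of $G$. The GNS construction gives a unitary representation $\pi$ of $G$ and a faithful normal tracial state $\tau$ on $M=\pi(G)''$ with $\varphi=\tau \circ \pi$. Since $\varphi$ is extremal, the center of $M$ is $\CC$.

We assume that $\varphi$ is not a homomorphism to $\CC^\times$. Then $\pi(G)$ is not abelian, so $\ker\pi \subset Z$ by Proposition \ref{normal}. If $\pi(x)$ is a scalar, then $[x,G] \subset Z$, and $x \in Z$ by \ref{trd}(d). In particular,

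(a) no nontrivial element of a root group acts as a scalar.

\begin{lem}\label{vanish}
Let $z$ be a good barrier. Then $\varphi$ vanishes on $C(z)$.
\end{lem}

Proof. Let $y=un$ with $u \in U_z$ and $n \in \dot zT$. By Lemma \ref{barrier}(2), there is a root $\g$ with $z \in \g$ and $z\g \ll \g$. Choose $1 \neq x_0 \in U_{-\g}$, and put
$$x_j=n^jx_0n^{-j} \in U_{-z^j\g} \qquad (j \in \ZZ).$$
These elements have order $p$. Since $-z^j\g \ll -z^{j+1}\g$, Lemma \ref{comm} shows that they commute with each other. It also shows, for any root $\a$, that

(b) if $\a \cap z^k\g=\emptyset$, then $U_\a$ commutes with $x_j$ for $j>k$;

(c) if $\a \subset \g$, then $U_{-\a}$ commutes with $x_j$ for $j<0$.

Let $\zeta$ be a $p$-th root of unity. For $I \subset \ZZ$, let $e_\zeta(I) \in M$ be the projection onto the vectors on which $\pi(x_j)$ acts by $\zeta$ for all $j \in I$. Conjugation by $\pi(n)$ takes $e_\zeta(I)$ to $e_\zeta(I+1)$. So the projections $e_\zeta([k,\infty))$ have the same trace, and they increase with $k$. Since $\tau$ is faithful, they are all equal, and hence equal to $e_\zeta(\ZZ)$. In the same way, $e_\zeta((-\infty,k])=e_\zeta(\ZZ)$ for all $k$.

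By Lemma \ref{basic}(1) and \ref{chain}(a), there is a root $\mu \subset \g \setminus z\g$ cut by no simple wall. By (b) and (c), $e_\zeta(\ZZ)$ commutes with $\pi(U_\a)$ and $\pi(U_{-\a})$ for all roots $\a \subset \mu$. The subgroup generated by these root groups contains a representative of $r_\mu$. It also contains $U_{\pm r_\mu\a_s}$ for each $s$, since one of $\pm r_\mu\a_s$ lies in $\mu$. So it is $G$. Thus $e_\zeta(\ZZ)$ is central in $M$. It is not $1$, by (a). Therefore

(d) $e_\zeta([k,\infty))=0$ for all $\zeta$ and $k$.

Let $\a$ be a root with $1 \in \a$ and $z \notin \a$. Since $z$ is good, $z^{k+1} \notin \a$ for all $k \ge 0$. For $k$ large, the wall of $\a$ does not cut $z^k\g$, by \ref{chain}(a). As $z^{k+1} \in z^k\g$, we get $\a \cap z^k\g=\emptyset$. By (b) and \ref{trd}(c), there is $k$ such that $u$ commutes with $x_j$ for all $j \ge k$. Then $yx_jy\i=x_{j+1}$ for $j \ge k$.

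For $m \ge k$, let $A_m$ be the finite abelian group generated by $x_k,\ldots,x_m$. The map $x \mapsto x \cdot yx\i y\i$ is a homomorphism from $A_m$ onto the group generated by the $x_jx_{j+1}\i$ with $k \le j \le m$. Let $f_m$ be the projection onto the vectors fixed by the latter group. Then
$$\varphi(y)=\frac{1}{|A_m|}\sum_{x \in A_m}\varphi(xyx\i)=\tau(f_m\pi(y)).$$
So $|\varphi(y)| \le \tau(f_m)$. Now $f_m=\sum_\zeta e_\zeta([k,m+1])$, which decreases to $0$ by (d). Hence $\varphi(y)=0$. \qed

\subsection{} Proof of Theorem C. Let $\varphi$ be as above and $g \notin Z$. After conjugating $g$, we may choose $h$ as in Theorem \ref{key}. Put $g_j=h^{-j}gh^j$. For $j<k$ we have
$$g_j\i g_k=h^{-j}\,[g,h^{k-j}]\,h^j,$$
so $\varphi(g_j\i g_k)=0$ by Lemma \ref{vanish}. Thus the $\pi(g_j)$ form an infinite orthonormal family in $L^2(M,\tau)$. Each of them has inner product $\varphi(g)$ with $1$. By Bessel's inequality, $\varphi(g)=0$. \qed

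\begin{cor}\label{free}
Let $G$ be as in Theorem C, and let $\bar G=G/Z$ act ergodically on a standard probability space $(X,\nu)$, preserving $\nu$. Then either the action is essentially free, or $\nu$ is carried by one finite orbit.
\end{cor}

\begin{rmk}
The deduction of such a statement from a classification of characters is well known; see \cite{PT}.
\end{rmk}

Proof. The function $\psi(g)=\nu(\{x \in X; gx=x\})$ is a trace on $\bar G$. It is the matrix coefficient of the vector $x \mapsto \delta_x$ in the representation $\int_X^\oplus \ell^2(\bar Gx)\,d\nu(x)$. By Theorem C and the Krein-Milman theorem, $\psi$ is a convex combination of the indicator function of $\{1\}$ and the finitely many homomorphisms $\bar G \to \CC^\times$.

If the action is not essentially free, one of these homomorphisms occurs with positive weight. The representation then contains a nonzero vector fixed by the finite index subgroup $[\bar G,\bar G]$. So the finite orbits have positive measure, and by ergodicity one of them carries $\nu$. \qed

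\end{document}
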